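# Square-root discrepancy on arithmetic progressions: a problem of Erdős and a conjecture of Fox, Xu and Zhou

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the integers have a two-colouring in which every arithmetic progression of difference $d$, of any position and length, has imbalance $d^{1/2+o(1)}$. The exponent $1/2$ is optimal by a theorem of Roth. This determines the exponent in a 1966 problem of Erdős, for which Beck's bound was $d^{8+\varepsilon}$. More precisely, imbalance $O(h(d))$ is attainable whenever $\sum h(d)^{-2}<\infty$. For monotone $h$, this condition is necessary and sufficient for such colourings to have positive entropy. The same general theorem proves the Fox–Xu–Zhou conjecture on progressions in grids, together with its extension to convex bodies.

## 1. Introduction

All progressions are finite. A *colouring* is a function with values $\pm1$. For a real function $x$ we write $x(P)=\sum_{t\in P}x(t)$. For $x:\mathbb Z\to\mathbb R$ put
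$$D_x(d)=\sup\{|x(P)|:\ P\subset\mathbb Z\text{ is a progression of difference }d\}.$$

### 1.1 Previous results

**Progressions of unbounded length.** Erdős [E] asked how slowly $D_\chi(d)$ can grow for a single colouring $\chi$. This is Problem 177 in Bloom's list of Erdős problems. By compactness, it does not matter whether one colours $\mathbb N$ or $\mathbb Z$.

- Roth's theorem [R] gives $\max_{d\le k}D_\chi(d)\gg\sqrt k$ for every $\chi$.
- Cantor, Erdős, Schreiber and Straus obtained $D_\chi(d)\ll d!$ (see [E]).
- Beck [B2] obtained $D_\chi(d)\ll_\varepsilon d^{8+\varepsilon}$. This is the best published bound I know of.

If only the differences $d\le k$ have to be balanced, Beck and Spencer [BS] came within a power of $\log k$ of Roth's bound. Their colouring and their estimates depend on $k$.

**Finite regions.** For finite $\Omega\subset\mathbb Z^r$, let $\operatorname{disc}(\Omega)=\min_\chi\max_P|\chi(P)|$, where $P$ ranges over the progressions contained in $\Omega$. After work of Roth [R] and Beck [B1], Matoušek and Spencer [MS] showed that $\operatorname{disc}([N])\asymp N^{1/4}$. For $\Omega=[N_1]\times\dots\times[N_r]$ put
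$$R(\mathbf N)=\max_{I\subseteq[r]}\Big(\prod_{i\in I}N_i\Big)^{1/(2|I|+2)}.$$
Fox, Xu and Zhou [FXZ] proved that $\operatorname{disc}(\Omega)\gg_r R(\mathbf N)$. They proved a matching upper bound for boxes close to cubes, and conjectured that it holds for all boxes.

Li and Nikolov [LN] proved the upper bound $O_r(R(\mathbf N)\sqrt{\log|\Omega|})$. For a convex body $K\subset\mathbb R^r$ they defined
$$f(K)^2=\inf\{s>0:\ |\mathbb Z^r\cap s^{-1}(K-K)|\le s\}.$$
They proved $\sup_v\operatorname{disc}(\mathbb Z^r\cap(K+v))\gg_r f(K)$, again with an upper bound larger by the square root of a logarithm.

### 1.2 New results

Throughout, $C=3\cdot10^{10}$. We make no attempt to optimise constants.

**Theorem A.** *If $h:\mathbb N\to[1,\infty]$ satisfies $\sum_d h(d)^{-2}\le1$, then some colouring $\chi$ of $\mathbb Z$ has $D_\chi(d)\le Ch(d)$ for all $d$. In particular:*

1. *There is a colouring with $D_\chi(d)\ll\sqrt{d\log d}\,\log\log d$ for $d\geq 3$, and with $D_\chi(1),D_\chi(2)$ finite.*
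2. *For any $k$ prescribed differences, there is a colouring with $D_\chi(d)\le C\sqrt k$ for each of them.*

Thus the exponent in Erdős's problem is $1/2$, and $\min_\chi\max_{d\le k}D_\chi(d)\asymp\sqrt k$.

The series in Theorem A is an exact threshold in two senses. A closed shift-invariant set of sequences over a finite alphabet has *positive entropy* if, for some $c>0$ and all large $q$, its members have at least $e^{cq}$ distinct restrictions to $[q]$.

**Theorem B.** *For nondecreasing $h:\mathbb N\to[1,\infty)$, the following are equivalent.*

- (a) *$\sum_d h(d)^{-2}<\infty$.*
- (b) *For some $C'$, the set of colourings with $D_\chi\le C'h$ has positive entropy.*
- (c) *For some $C'$, every $u:\mathbb Z\to[-\frac14,\frac14]$ admits a colouring $\chi$ with $D_{\chi-u}\le C'h$.*

I do not know whether exceptional colourings, necessarily of zero entropy, can exist when the series diverges. So in Erdős's problem itself a factor $(\log d)^{1/2+o(1)}$ remains between the bounds.

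**Theorem C.** *For every convex body $K\subset\mathbb R^r$ there is a colouring of $\mathbb Z^r$ with $|\chi(P)|\le4C\sqrt r\,f(K)$ for every progression $P$ contained in a translate of $K$. In particular,*
$$\operatorname{disc}([N_1]\times\dots\times[N_r])\le7C\sqrt r\,R(\mathbf N).$$

Together with the lower bounds above, this proves the Fox–Xu–Zhou conjecture and gives $\sup_v\operatorname{disc}(\mathbb Z^r\cap(K+v))\asymp_r f(K)$.

Theorems A and C are special cases of one statement.

**Theorem D.** *Let $(b_i,L_i,h_i)$ be a countable family with $b_i\in\mathbb Z^r\setminus\{0\}$, $L_i\in[1,\infty]$ and $h_i\in[1,\infty)$. Repetitions are allowed. Suppose that*
$$\sum_i h_i^{-2}\exp(-h_i^2/L_i)\le1.\tag{1}$$
*Then some colouring $\chi$ of $\mathbb Z^r$ satisfies $|\chi(P)|\le Ch_i$ for every $i$ and every progression $P$ of difference $b_i$ with at most $L_i$ terms.*

### 1.3 Method and credit

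Theorem A bounds, in the maximum norm, all signed prefix sums of the vectors $(h(d)^{-1}e_{d,\,t\bmod d})_d$. These vectors have Euclidean norm at most one. The Komlós theorem of Guo, Fang and Lu [GFL] controls only one such sum. The corresponding statement for all prefixes of arbitrary vectors is false, by a result of Kintali (see [KL, §1]). So the structure of progressions has to be used.

We build on the following ideas.

- Nearly translation-invariant densities produce signs. This is due to [GFL], following Smirnov and Vershynin. We use the splitting argument of Karingula and Lovett [KL].
- The signs may be shifted by a clipped linear predictor. This comes from OpenAI's proof of the Euclidean Steinitz theorem [O, §2]. Related linear feedback appears in [ALS].
- The Fisher information of a Gaussian density with a barrier can be computed from its Hessian, as in Akbas and Sra [AS, §3.1].
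- Progressions split into dyadic blocks, as in [B1, MS].

We add three ingredients. The first is a full-colouring criterion in which each constraint is discounted by a Gaussian tail factor (Section 2). The second is a translation-invariant filter, the reciprocal of a Lambert series, that controls all differences at once (Section 3). The third is an averaging over the phases of the dyadic blocks, which spreads the cost of the constraints evenly over the coordinates (Section 4).

Beyond elementary analysis, the upper bounds use only Prékopa's theorem [P] that marginals of log-concave functions are log-concave.

## 2. A criterion for full colourings

The first lemma is a total-variation version of the adaptive signing proposition of [O], proved by the method of [KL].

**Lemma 1.** *Let $\rho$ be an even probability density on $\mathbb R^n$ with bounded support, and suppose that $\|\rho-\rho(\cdot+6e_j)\|_1\le\frac13$ for all $j$. Let $p_j:\mathbb R^{j-1}\to[-\frac12,\frac12]$ be arbitrary functions. Then there is $y\in\operatorname{conv}\{\rho>0\}$ with*
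$$y_j+p_j(y_1,\dots,y_{j-1})\in\{-1,1\}\tag{2}$$
*for all $j$.*

*Proof.* We prove the following by induction on $m\le n$, for all $k\ge0$ simultaneously.

> Let $\rho$ be a probability density with bounded support on $\mathbb R^n\times\{0,1\}^k\subset\mathbb R^{n+k}$, with respect to Lebesgue measure times counting measure. Let $\bar\rho$ be its barycentre. If the shift bound holds for $j\le m$, then there are $y_1,\dots,y_m$ satisfying (2) with $\bar\rho+\sum_{j\le m}y_je_j\in\operatorname{conv}\{\rho>0\}$.

The lemma is the case $m=n$, $k=0$. The case $m=0$ holds because, in finite dimensions, the barycentre of a probability measure concentrated on a bounded convex set lies in that set.

For $m\ge1$, define a probability density on $\mathbb R^n\times\{0,1\}^{k+1}$ by
$$\rho'(z,0)=\tfrac12\max\{\rho(z+3e_m),\rho(z-3e_m)\},$$
$$\rho'(z,1)=\tfrac12\min\{\rho(z+3e_m),\rho(z-3e_m)\}.$$
Its barycentre is $(\bar\rho,\beta)$, where
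$$\beta=\tfrac12\big(1-\tfrac12\|\rho-\rho(\cdot+6e_m)\|_1\big)\ge\tfrac5{12}.$$
Sorting the two entries of a pair does not increase $\ell_1$ distances between pairs. Hence $\rho'$ satisfies the shift bounds for $j<m$.

Induction gives $y_1,\dots,y_{m-1}$ satisfying (2) and a finite convex combination
$$(z,\beta)=\sum_l\lambda_l(z_l,s_l),\qquad z=\bar\rho+\sum_{j<m}y_je_j,\qquad\rho'(z_l,s_l)>0.$$
The terms with $s_l=1$ have total weight $\beta$, and for these both points $z_l\pm3e_m$ lie in $\{\rho>0\}$. If $s_l=0$, then $z_l+3\sigma_le_m$ lies in $\{\rho>0\}$ for some sign $\sigma_l$. Therefore $z+te_m\in\operatorname{conv}\{\rho>0\}$ for every $t$ in
$$J=3\sum_{l:\,s_l=0}\lambda_l\sigma_l+[-3\beta,3\beta].$$
This is a closed subinterval of $[-3,3]$ of length at least $5/2$.

Put $p=p_m(y_1,\dots,y_{m-1})$. Removing the two points $\pm1-p$ from $[-3,3]$ leaves three intervals. Each has length at most $5/2$, and none is closed. So $J$ contains one of the two points, and we take it as $y_m$. ∎

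Put $\kappa=10^{-4}$. For a finite list $\mathcal A$ of vectors in $\mathbb R^n$, called *rows*, define
$$K(\mathcal A)=\{y:\ |\langle a,y\rangle|\le1\text{ for all }a\in\mathcal A\},\qquad\Lambda_j(\mathcal A)=\sum_{a\in\mathcal A}a_j^2\,e^{-\kappa/|a|^2}.$$
Here $|a|$ is the Euclidean norm, and zero rows are discarded. We call $\Lambda_j$ the *load* on coordinate $j$.

**Lemma 2.** *If $\mathcal A$ spans $\mathbb R^n$, there is an even $C^2$ probability density $\rho$, supported in $K(\mathcal A)$, such that*
$$\|\partial_j\rho\|_1^2\le\tfrac1{900}+360\,\Lambda_j(\mathcal A)\qquad\text{for all }j.$$

*Proof.* Let $w(t)=1-(2|t|-1)_+^3$ and $\varphi=w_+^3$. The function $\varphi$ is even, $C^2$ and log-concave. It equals $1$ on $[-\frac12,\frac12]$ and is positive exactly on $(-1,1)$. On $(-1,1)$ put $\psi=-\log\varphi$. There $|w'|\le6$ and $0\le-w''\le24$, so
$$0\le\varphi\psi''=3w(w'^2-ww'')\le180.\tag{3}$$
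Also $\psi''=0$ on $[-\frac12,\frac12]$.

Take
$$\rho(y)\ \propto\ e^{-|y|^2/1800}\prod_{a\in\mathcal A}\varphi(\langle a,y\rangle).$$
This is $C^2$ with compact support. On $\{\rho>0\}$ write $\rho=e^{-V}$, so that
$$\partial_j^2\rho=\rho\,(\partial_jV)^2-\rho\,\partial_j^2V.$$
The last term is bounded, by (3), and $\int\partial_j^2\rho=0$. Let $Y$ have density $\rho$. By Cauchy–Schwarz,
$$\|\partial_j\rho\|_1^2\le\int\rho\,(\partial_jV)^2=\int\rho\,\partial_j^2V=\frac1{900}+\sum_{a}a_j^2\,\mathbb E\,\psi''(\langle a,Y\rangle).\tag{4}$$

Fix $a$. Integrating over the hyperplanes orthogonal to $a$ shows that $\langle a,Y\rangle$ has density proportional to
$$\varphi(t)\,e^{-t^2/(1800|a|^2)}\,g(t),$$
where $g$ is the integral of the remaining factors. The function $g$ is even, and it is log-concave by Prékopa's theorem. It is therefore nonincreasing on $[0,\infty)$.

If $g(1/4)=0$, the corresponding expectation in (4) vanishes. Otherwise, bound its numerator on $[\frac12,1]$ using (3), and restrict its normalising integral to $[0,\frac14]$. This gives
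$$\mathbb E\,\psi''(\langle a,Y\rangle)\le\frac{\frac12\cdot180\,e^{-1/(7200|a|^2)}g(1/4)}{\frac14\,e^{-1/(28800|a|^2)}g(1/4)}=360\,e^{-1/(9600|a|^2)}\le360\,e^{-\kappa/|a|^2}.$$
Substituting in (4) proves the lemma. ∎

**Proposition 3.** *Let $H$ be a lower triangular $n\times n$ matrix with ones on the diagonal. Let $Q$ be a convex subset of $\{y:\|Hy-y\|_\infty\le\frac14\}$. Suppose that a random list $\mathcal A$, with finitely many possible values, satisfies*
$$K(\mathcal A)\subseteq Q\ \text{ always},\qquad\mathbb E\,\Lambda_j(\mathcal A)\le10^{-6}\ \text{ for every }j.$$
*Then for every $u\in[-\frac14,\frac14]^n$ there is $y\in Q$ with $u+Hy\in\{-1,1\}^n$.*

*Proof.* Append the rows $10^{-3}e_1,\dots,10^{-3}e_n$. The list now spans, and each load has grown by at most $10^{-6}$. Let $\rho$ be the expectation of the densities given by Lemma 2. Then $\rho$ is even and $\{\rho>0\}\subseteq Q$. By Jensen's inequality,
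$$\|\partial_j\rho\|_1^2\le\tfrac1{900}+720\cdot10^{-6}<18^{-2}.$$
Hence $\|\rho-\rho(\cdot+6e_j)\|_1\le6\|\partial_j\rho\|_1\le\frac13$.

The number $u_j+(Hy-y)_j$ depends only on $y_1,\dots,y_{j-1}$. Let $p_j$ be the point of $[-\frac12,\frac12]$ nearest to it. Lemma 1 gives $y\in Q$ satisfying (2). Since $y\in Q$, we have $p_j=u_j+(Hy-y)_j$ at this point. So (2) says that $u+Hy\in\{-1,1\}^n$. ∎

## 3. The filter

For a power series $G=\sum_{k\ge0}G_kz^k$, write $\|G\|^2=\sum_k|G_k|^2$. If $G$ is holomorphic in the unit disc, this is the supremum over $\varrho<1$ of the mean of $|G|^2$ on the circle $|z|=\varrho$.

**Lemma 4.** *Let $d_i$ be finitely many positive integers, and let $\alpha_i>0$ satisfy $\alpha:=\sum_i\alpha_i\le\frac12$. Put*
$$A(z)=1+\sum_i\alpha_i\frac{z^{d_i}}{1-z^{d_i}},\qquad F=\frac1A.$$
*Then $F$ is holomorphic in the unit disc, has real coefficients, and satisfies $F(0)=1$. Moreover,*
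$$|F|\le2,\qquad\|F-1\|^2\le2\alpha,\qquad\Big\|\frac F{1-z^{d_i}}\Big\|^2\le\frac1{\alpha_i}\quad\text{for every }i.$$

*Proof.* For $|w|<1$ we have $\operatorname{Re}\frac w{1-w}>-\frac12$. Hence $\operatorname{Re}A\ge1-\alpha/2$, so $F$ is holomorphic and $|F|\le(1-\alpha/2)^{-1}\le2$. Since $F(0)=1$,
$$\|F-1\|^2=\|F\|^2-1\le(1-\alpha/2)^{-2}-1\le2\alpha.$$

Fix $i$ and put
$$w=z^{d_i},\qquad B=A-\frac{\alpha_iw}{1-w},\qquad s=w\Big(1-\frac{\alpha_i}B\Big).$$
We have $\operatorname{Re}B\ge1-(\alpha-\alpha_i)/2$, so $2\operatorname{Re}B-\alpha_i\ge1$. Thus $s$ is holomorphic, $s(0)=0$, and
$$1-|s|^2\ge1-\Big|1-\frac{\alpha_i}B\Big|^2=\frac{\alpha_i(2\operatorname{Re}B-\alpha_i)}{|B|^2}\ge\frac{\alpha_i}{|B|^2}.$$
Also $(1-w)A=B(1-s)$. Therefore
$$\alpha_i\Big|\frac F{1-w}\Big|^2=\frac{\alpha_i}{|B|^2|1-s|^2}\le\frac{1-|s|^2}{|1-s|^2}=\operatorname{Re}\frac{1+s}{1-s}.$$
The right side is harmonic and equals $1$ at $z=0$. Its mean on every circle $|z|=\varrho$ is therefore $1$, which proves the last estimate. ∎

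## 4. Proof of the main theorem

We first prove a finite statement. The vector $u$ and the set $W$ are needed only for Theorem B.

**Proposition 5.** *Let $(d_i,L_i,h_i)$ be a finite family as in Theorem D, with $d_i\in\mathbb N$, satisfying (1). Let $n,q,t_0$ be integers with $q\ge10^8$ and $0\le t_0\le n-q$. Let $u\in[-\frac14,\frac14]^n$, and let $W\subseteq\{-1,1\}^q$ satisfy $|W|\le\exp(10^{-6}q)$. Then there is $x\in\mathbb R^n$ with $u+x\in\{-1,1\}^n$ such that:*

- (i) *$|x(P)|\le Ch_i$ for every $i$ and every progression $P\subseteq[n]$ of difference $d_i$ with at most $L_i$ terms;*
- (ii) *$\big|\sum_{k=1}^qw_kx_{t_0+k}\big|\le q/2$ for every $w\in W$.*

*Proof.* Put $\eta=10^{-9}$ and $M=10^9$. Call $i$ *long* if $L_i\ge h_i^2$, and *short* otherwise. By (1),
$$\sum_{i\text{ long}}h_i^{-2}\le e.\tag{5}$$
Apply Lemma 4 to the long indices, with $\alpha_i=\eta h_i^{-2}$. Then $\alpha\le e\eta$. If there are no long indices, $F=1$.

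For a real power series $G$ and $t\in[n]$, define the row $G[t]\in\mathbb R^n$ by
$$\langle G[t],y\rangle=\sum_{j=1}^tG_{t-j}\,y_j.$$
Let $H$ be the matrix with rows $F[t]$. It is lower triangular with ones on the diagonal. Write $x=Hy$, and set $x_t=0$ for $t\le0$. Then for every $G$,
$$\langle(GF)[t],y\rangle=\sum_{k\ge0}G_kx_{t-k}.\tag{6}$$

Let $Q$ be the set of $y$ for which $\|x-y\|_\infty\le\frac14$ and $x$ satisfies (i) and (ii). This set is convex. It suffices to construct a random list of rows satisfying the hypotheses of Proposition 3.

**Step 1: the rows.** Let $m_i$ be the largest power of two not exceeding $\min(L_i,h_i^2)$. Choose $\theta$ uniformly from $\{1,\dots,\max_im_i\}$ and define
$$\operatorname{rank}_i(t)=\lfloor t/d_i\rfloor+\theta.$$
For each $t$ and each power of two $s\le m_i$, the event $s\mid\operatorname{rank}_i(t)$ has probability $1/s$. Put
$$\Delta_{i,s}=Mh_i(s/m_i)^{1/4}.$$
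The list $\mathcal A$ consists of the following rows $G[t]$, with $t\in[n]$.

- **Type I.** Take $G=4(F-1)$ and every $t$.
- **Type II.** For each $i$ and each $s\in\{1,2,4,\dots,m_i\}$, take
$$G=\Delta_{i,s}^{-1}\big(1+z^{d_i}+\dots+z^{(s-1)d_i}\big)F$$
and every $t$ with $s\mid\operatorname{rank}_i(t)$.
- **Type III.** For each long $i$, take $G=(Mh_i)^{-1}F/(1-z^{d_i})$ and every $t$ with $m_i\mid\operatorname{rank}_i(t)$.
- **Type IV.** For each $w\in W$, take $G=\frac2qF\sum_{k=1}^qw_kz^{q-k}$ and $t=t_0+q$.

**Step 2: $K(\mathcal A)\subseteq Q$ for every $\theta$.** Let $y\in K(\mathcal A)$. Type I gives $\|x-y\|_\infty\le\frac14$. By (6), Type IV gives (ii).

To prove (i), fix $i$ and drop it from the notation. The rank identifies each residue class modulo $d$ with $\mathbb Z$. A progression $P\subseteq[n]$ of difference $d$ then becomes an interval. This interval is the disjoint union of its maximal dyadic subintervals $(ks-s,ks]$, where $s$ is a power of two, and there are at most two of each length $s$.

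If $|P|<2m$, all these lengths are at most $m$. By (6) and Type II,
$$|x(P)|\le2\sum_{s=1,2,4,\dots,m}\Delta_s\le\frac{2Mh}{1-2^{-1/4}}<13Mh.\tag{7}$$
This settles the case of short $i$, since then $L<2m$.

Suppose that $i$ is long and $|P|\ge2m$. Let $t_1\le t_2$ be the first and last elements of $P$ whose rank is divisible by $m$. Put $S_t=\sum_{k\ge0}x_{t-kd}$. Then
$$x(P)=x(P\cap[1,t_1])+(S_{t_2}-S_{t_1})+x(P\cap(t_2,n]).$$
The two end pieces have at most $m$ terms each, so (7) applies to them. Type III gives $|S_{t_1}|,|S_{t_2}|\le Mh$. Hence $|x(P)|\le28Mh\le Ch$.

**Step 3: the expected loads.** Suppose that $\|G\|^2\le v$, and that each row $G[t]$ is included with probability at most $p$. The $j$th entry of $G[t]$ depends only on $t-j$. So we have both
$$|G[t]|^2\le v\quad\text{for every }t,\qquad\sum_tG[t]_j^2\le v\quad\text{for every }j.$$
This is where translation invariance is used. The expected load of these rows on any coordinate is therefore at most
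$$p\,v\,e^{-\kappa/v}.\tag{8}$$
We apply this to each type, using Lemma 4.

*Type I.* Here $\|G\|^2\le32\alpha$, so the load is at most $32e\eta<10^{-7}$.

*Type II.* Fix $i$ and $s$, and put $\tau=(m_i/s)^{1/2}\ge1$. Since $|F|\le2$, we may take
$$p=\frac1s,\qquad v=\frac{4s}{\Delta_{i,s}^2}=\frac{4m_i}{\tau M^2h_i^2}.$$
Then $pv=4\tau/(M^2h_i^2)$. Since $h_i^2/m_i\ge1$ and $m_i\le L_i$,
$$\frac\kappa v\ge2\tau\frac{h_i^2}{m_i}\ge\tau+\frac{h_i^2}{m_i}\ge\tau+\frac{h_i^2}{L_i}.$$
So (8) is at most $4M^{-2}\,\tau e^{-\tau}\,h_i^{-2}e^{-h_i^2/L_i}$. The sum of $\tau e^{-\tau}$ over $\tau=2^{k/2}$, $k\ge0$, is less than $2$. By (1), the total over all $i$ and $s$ is at most $8M^{-2}$.

*Type III.* We may take $v=1/(\eta M^2)$ and $p=1/m_i\le2/h_i^2$. By (5), the total is at most $2e/(\eta M^2)<10^{-8}$.

*Type IV.* We may take $v=16/q$ and $p=1$. The total is at most
$$|W|\,\frac{16}q\,e^{-\kappa q/16}\le\frac{16}q<2\cdot10^{-7}.$$

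The four contributions sum to less than $10^{-6}$. Proposition 3 completes the proof. ∎

**Corollary 6.** *Let $(d_i,L_i,h_i)$ be a countable family as in Theorem D, with $d_i\in\mathbb N$, satisfying (1). Call $x:\mathbb Z\to\mathbb R$ balanced if $|x(P)|\le Ch_i$ for every $i$ and every progression $P$ of difference $d_i$ with at most $L_i$ terms. Then:*

1. *For every $u:\mathbb Z\to[-\frac14,\frac14]$ there is a colouring $\chi$ such that $\chi-u$ is balanced.*
2. *For every $q\ge10^8$, the balanced colourings have more than $\exp(10^{-6}q)$ distinct restrictions to $[q]$.*

*Proof.* Fix $u$, an integer $q\geq10^8$, and a set $W$ as in Proposition 5. After a translation, apply that proposition to the first $k$ triples on the interval $[1-k,q+k]$, with the window in (ii) placed at $[q]$. As $k\to\infty$, a subsequence of the colourings $u+x$ converges pointwise. Its limit $\chi$ has $\chi-u$ balanced and
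$$\Big|\sum_{t=1}^qw_t(\chi(t)-u(t))\Big|\le q/2\qquad(w\in W).$$
Taking $W=\emptyset$ proves the first assertion.

If the second fails for some $q$, take $u=0$ and let $W$ be the set of all restrictions to $[q]$ of balanced colourings. The restriction $w$ of the resulting $\chi$ lies in $W$. But $\sum_tw_t\chi(t)=q$, a contradiction. ∎

**Proof of Theorem D.** By compactness we may assume that the family is finite. Choose a homomorphism $\pi:\mathbb Z^r\to\mathbb Z$ with $\pi(b_i)\ne0$ for all $i$. Corollary 6 gives a balanced colouring $\chi_0$ for the triples $(|\pi(b_i)|,L_i,h_i)$. The map $\pi$ sends a progression of difference $b_i$ bijectively onto a progression of difference $|\pi(b_i)|$. So $\chi_0\circ\pi$ has the required property. ∎

**Proof of Theorem A.** Apply Theorem D to the triples $(d,\infty,h(d))$ with $h(d)<\infty$. For the first special case, take $h(d)$ to be a large constant times $\sqrt{d\log(2d)}\,\log\log(16d)$. For the second, take $h=\sqrt k$ on the prescribed differences and $h=\infty$ elsewhere. ∎

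## 5. Grids and convex bodies

**Proof of Theorem C.** Let $\|\cdot\|_K$ be the norm with unit ball $K-K$, and let $\zeta(t)$ count the points $b\in\mathbb Z^r$ with $\|b\|_K\le t$. Put $s=2f(K)^2$. Since $\zeta\ge1$ and $\zeta$ is nondecreasing, we have $s\ge2$ and $\zeta(1/s)\le s$.

By the usual volume argument, a ball of radius $k/s$ is covered by at most $(4k+1)^r$ balls of radius $1/(2s)$. Each small ball contains at most $\zeta(1/s)$ lattice points, since their differences have norm at most $1/s$. Hence
$$\zeta(k/s)\le(4k+1)^rs.\tag{9}$$

Suppose that a progression of difference $b$ with $\ell\ge2$ terms lies in a translate of $K$. Then $(\ell-1)\|b\|_K\le1$. So $\|b\|_K\le1$ and $\ell\le L_b:=2/\|b\|_K$.

Use the triples $(b,L_b,h)$ for all $b\in\mathbb Z^r$ with $0<\|b\|_K\le1$, where $h^2=8rs$. Group the vectors according to $k<s\|b\|_K\le k+1$. Using (9), and $4k+5\le9^k$ for $k\ge1$, we get
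$$\sum_be^{-h^2/L_b}=\sum_be^{-4rs\|b\|_K}\le s+s\sum_{k\ge1}(9e^{-4})^{rk}\le2s\le h^2.$$
So (1) holds, and Theorem D gives the bound $Ch=4C\sqrt r\,f(K)$. Progressions with one term satisfy this bound trivially.

For a grid, take $K=\prod_i[\frac12,N_i+\frac12]$. Write $R=R(\mathbf N)$ and $s_0=3R^2$, and let $I=\{i:N_i\ge s_0\}$. Then
$$\zeta(1/s_0)=\prod_i\big(1+2\lfloor N_i/s_0\rfloor\big)\le\prod_{i\in I}\frac{3N_i}{s_0}\le R^2\le s_0.$$
Hence $f(K)\le\sqrt3\,R$. Since $4\sqrt3<7$, the grid bound follows. ∎

## 6. The converse

Write $\|\theta\|$ for the distance from $\theta$ to $\mathbb Z$. We use three classical theorems.

- **Khintchine's theorem** [C, Ch. VII]. If $\psi>0$ is nonincreasing and $\sum_d\psi(d)=\infty$, then for Lebesgue-almost every $\theta$ there are infinitely many $d$ with $\|d\theta\|<\psi(d)$.
- **The Szegő–Kolmogorov theorem** [H, Ch. 4]. If a stationary square-integrable process $(x_t)$ has singular spectral measure, then $x_0$ lies in the closed linear span of $x_{-1},x_{-2},\dots$ in $L^2$.
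- **The variational principle** [W, Ch. 8]. A closed shift-invariant set of positive entropy over a finite alphabet carries a shift-invariant probability measure of positive entropy.

**Proposition 7.** *Let $E\subset\mathbb R$ be finite. Let $h:\mathbb N\to(0,\infty)$ be nondecreasing, with $\sum_dh(d)^{-2}=\infty$. Then $Y=\{x\in E^{\mathbb Z}:D_x\le h\}$ does not have positive entropy.*

*Proof.* The set $Y$ is closed and shift-invariant. Take any invariant probability measure on it. Let $\mu$ be the spectral measure of the coordinate process, so that $\mathbb E\,x_0x_k=\int e^{2\pi ik\theta}\,d\mu(\theta)$. For all $d$ and $L$,
$$\int\Big|\sum_{k=0}^{L-1}e^{2\pi ikd\theta}\Big|^2d\mu(\theta)=\mathbb E\Big|\sum_{k=0}^{L-1}x_{kd}\Big|^2\le h(d)^2.$$
The Cesàro means in $L$ of the integrand tend to $1/(2\sin^2\pi d\theta)$, read as $+\infty$ when $d\theta\in\mathbb Z$. Fatou's lemma gives
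$$\int\|d\theta\|^{-2}\,d\mu(\theta)\le2\pi^2h(d)^2.\tag{10}$$

Put $T_d=\sum_{k\le d}h(k)^{-2}$ and $\psi(d)=h(d)^{-2}/T_d$. The function $\psi$ is nonincreasing. Since $T_d\to\infty$, the Abel–Dini test gives
$$\sum_d\psi(d)=\infty,\qquad\sum_d\psi(d)^2h(d)^2=\sum_d\frac{h(d)^{-2}}{T_d^2}<\infty.$$
By (10), the sum $\sum_d\psi(d)^2\|d\theta\|^{-2}$ is finite for $\mu$-almost every $\theta$. By Khintchine's theorem, it is infinite for Lebesgue-almost every $\theta$. Hence $\mu$ is singular.

By the Szegő–Kolmogorov theorem, $x_0$ is almost surely determined by $x_{-1},x_{-2},\dots$. The entropy of the invariant measure is the conditional entropy of $x_0$ given this past, so it is zero. The variational principle completes the proof. ∎

**Proof of Theorem B.** If (a) holds, multiply $h$ by a constant so that $\sum h(d)^{-2}\le1$. Corollary 6, with every $L_i=\infty$, gives (b) and (c).

If (b) holds, Proposition 7 applied to $E=\{-1,1\}$ and $C'h$ gives (a).

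If (c) holds, apply it to every $u\in\{-\frac14,\frac14\}^{\mathbb Z}$. The sequences $\chi-u$ take values in $E=\{\pm\frac34,\pm\frac54\}$, and each value $\chi(t)-u(t)$ determines $u(t)$. So $\{x\in E^{\mathbb Z}:D_x\le C'h\}$ has at least $2^q$ restrictions to $[q]$ for every $q$. Proposition 7 again gives (a). ∎
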